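# Equilibria at every density and Euler hydrodynamics for attractive particle systems with multiple jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gobron and Saada characterised the attractive conservative systems with multiple jumps. They showed that the extremal translation invariant equilibria are indexed by a closed set $\mathcal R$ of densities, and derived hydrodynamics for nearest-neighbour models without "exchanges of discrepancies". We strengthen the last two results on $\mathbb Z$, with at most $K$ particles per site. First, we prove that $\mathcal R=[0,K]$ and that the flux is strictly concave, for a class containing totally asymmetric $K$-exclusion and an open set of totally asymmetric misanthrope rates. Second, we prove almost sure hydrodynamics for every irreducible attractive model whose jumps have a finite first moment.

## 1. Setting and results

### 1.1 The Gobron–Saada models

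Configurations are $\eta\in\{0,\dots,K\}^{\mathbb Z}$. If $(\eta(x),\eta(x+z))=(\alpha,\beta)$, then $k$ particles jump from $x$ to $x+z$ at rate $\Gamma^k_{\alpha,\beta}(z)$, for $1\le k\le\alpha\wedge(K-\beta)$. Put
$$\Sigma^k_{\alpha,\beta}(z)=\sum_{l>k}\Gamma^l_{\alpha,\beta}(z),\qquad p(z)=\max_{\alpha,\beta}\Sigma^0_{\alpha,\beta}(z),\qquad V=2\sum_z|z|p(z).$$
We assume $V<\infty$. By [GS, §2.2], the process is attractive if and only if, for all $z$, $k\ge0$, $\alpha\le\alpha'$ and $\beta\le\beta'$,
$$\Sigma^{k+\beta'-\beta}_{\alpha,\beta}\le\Sigma^k_{\alpha',\beta'},\qquad \Sigma^{k+\alpha'-\alpha}_{\alpha',\beta'}\le\Sigma^k_{\alpha,\beta}.\tag{1}$$

The coupling of [GS] can be built as follows. Attach to each pair $(x,x+z)$ a unit intensity Poisson process on $\mathbb R_+\times[0,p(z)]$. At a point $(t,U)$, called a *ring*, move $J=\#\{k\ge0:\Sigma^k_{\alpha,\beta}(z)>U\}$ particles. All copies use the same rings.

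Under (1), a ring preserves the order of configurations. Being conservative, it therefore does not increase their $\ell^1$ distance. Changing one coordinate at a time in (1) also gives
$$|J-J'|\le|\alpha-\alpha'|+|\beta-\beta'|.\tag{2}$$

The argument of [GS, §5.2] derives the following property from the irreducibility condition (IC) of that paper. It is the only irreducibility we use.

**(O)** Every translation invariant stationary law of the coupled pair is carried by $\{\eta\le\zeta\}\cup\{\eta\ge\zeta\}$.

It follows ([GS, §5], [BGRS06, Prop. 3.1]) that the extremal translation invariant stationary laws are
$$(\mathcal I\cap\mathcal S)_e=\{\nu_\rho:\rho\in\mathcal R\},$$
where $\mathcal R\subset[0,K]$ is closed and contains $0$ and $K$. The $\nu_\rho$ are stochastically ordered, and $\nu_\rho$ has density $\rho$ almost surely.

The *flux* is
$$G(\rho)=\nu_\rho(j)\quad(\rho\in\mathcal R),\qquad j(\eta)=\sum_{z,k}zk\,\Gamma^k_{\eta(0),\eta(z)}(z),$$
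extended affinely across the gaps of $\mathcal R$. It is Lipschitz by (2).

### 1.2 The best previous results

**The set $\mathcal R$.** Whether $\mathcal R=[0,K]$ is posed as an open problem in [BGRS06, §2.3]. The later general results [BGRS17, GS23] still give only a closed set. For totally asymmetric $K$-exclusion, Seppäläinen [S] proved that $G$ is concave. From his bounds, [BGRS06, Cor. 2.1] deduces that $0$ and $K$ are limit points of $\mathcal R$ and that $\mathcal R$ meets $[1/3,K-1/3]$. I know of no stronger result for $K\ge2$.

In percolation, the analogue of strict concavity of $G$ is differentiability of the limit shape. This was recently announced for planar first-passage percolation with Gamma weights [OAI] and for the corner growth model [JRS]. Those are different models, and neither paper is used here. Although $K$-exclusion has a last-passage representation, the general dynamics in Theorem 1 does not commute with minima of height functions, which is the property behind such representations.

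**Hydrodynamics.** For single-particle jumps without explicit equilibria, the limit is known for finite range [BGRS06, BGRS10] and under a finite third moment [MRS]. For multiple jumps, [GS] needs nearest-neighbour jumps and no exchanges of discrepancies. It also shows that its stability estimate fails without either restriction.

### 1.3 New results

Take $\mu_m\ge0$ and $w_{ij}\ge0$ for $1\le m,i,j\le K$, not all zero. Put $\gamma(i,j)=\sum_{i'\le i,\,j'\le j}w_{i'j'}$. Assume that for some $q\in(0,1)$ and all $1\le i<K$, $1\le j\le K$,
$$\begin{aligned}\gamma(i+1,j)-\gamma(i,j)&\le q\,[\gamma(i,j)-\gamma(i-1,j)],\\ \gamma(j,i+1)-\gamma(j,i)&\le q\,[\gamma(j,i)-\gamma(j,i-1)].\end{aligned}\tag{3}$$
The corresponding **concave model** has only jumps $x\to x+1$, with rates
$$\Gamma^k_{\alpha,\beta}(1)=\gamma(\alpha,K-\beta)\mathbf 1_{\{k=1\}}+\sum_m\mu_m\mathbf 1_{\{k=\min(m,\alpha,K-\beta)\}}.$$

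This class contains:

- $K$-exclusion ($w_{11}=1$, all else zero), and its versions with any batch size distribution.
- All rates $g(\alpha)\tilde g(K-\beta)$ with $g,\tilde g$ increasing, strictly concave and zero at $0$.
- A neighbourhood of $w_{ij}=2^{-i-j}$. This is an open subset of the $K^2$-dimensional space of totally asymmetric nearest-neighbour misanthrope rates.
- For $K=2$, an open subset of the five-dimensional space of totally asymmetric two-species models of [GS].

**Theorem 1.** Every concave model is attractive and satisfies (O). Moreover:

1. $G$ is strictly concave on $[0,K]$.
2. $\mathcal R=[0,K]$.
3. From every translation invariant initial law with almost sure density $\rho$, the process converges in law to $\nu_\rho$. Each $\nu_\rho$ is mixing under translations.

Define the *height* at the bond $(x,x+1)$ as follows: $h_t(x-1)-h_t(x)=\eta_t(x)$, $h_0(0)=0$, and $h_t(x)-h_0(x)$ is the net current across the bond.

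**Theorem 2.** Assume (1), (O) and $V<\infty$. Let $\eta_0^N$ be configurations with $N^{-1}\sum_x\eta^N_0(x)\delta_{x/N}\to u_0\,dx$ vaguely. Almost surely, $N^{-1}h^N_{Nt}(\lfloor Nx\rfloor)$ converges locally uniformly to the viscosity solution of
$$\partial_th=G(-\partial_xh),\qquad h(0,x)=-\int_0^xu_0.\tag{4}$$
Hence $N^{-1}\sum_x\eta^N_{Nt}(x)\delta_{x/N}$ converges, locally uniformly in $t$, to the entropy solution of $\partial_tu+\partial_xG(u)=0$.

Random initial data independent of the rings are covered by Fubini's theorem. Theorem 2 removes both restrictions of [GS]. For example, the two-species model no longer needs $\Gamma^2_{1,-1}\le\Gamma^1_{0,0}$. For single-particle jumps, it lowers the third moment of [MRS] to the first.

I do not prove $\mathcal R=[0,K]$ for all attractive models, and I do not treat unbounded occupation numbers.

We use three standard facts about (4). Its Lipschitz viscosity solution is unique [CL, I]. The function $-\partial_xh$ is the entropy solution [KR]. If $h(0,x)=K(-x)^+$, Hopf's formula [BE] gives
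$$h(t,x)=\max_{0\le\rho\le K}\,(tG(\rho)-\rho x).\tag{5}$$

## 2. Proof of Theorem 2

We prove a local form of the macroscopic stability of Bramson and Mountford [BM], using the total variation of a function of the height difference. We then identify the limit by comparison, in the spirit of [Re].

A ring on sites $y<y'$ has *length* $y'-y$ and *covers* the bonds $y,\dots,y'-1$. Put $\varepsilon_L=\sum_{|z|>L}|z|p(z)$. Below, $Q$ is any space-time rectangle with rational corners. The ergodic theorem gives, almost surely,
$$N^{-2}\,\#\{(\text{ring of length}>L,\ \text{bond it covers})\text{ in }NQ\}\to\varepsilon_L|Q|.\tag{6}$$
Heights are $K$-Lipschitz in space. Using (6) with $L=0$ on thin rectangles, we see that the rescaled heights are almost surely precompact for locally uniform convergence, with Lipschitz limits.

We also use *compensation*. Suppose that bounded predictable weights are summed over rings of total rate $O(N)$ during a time $O(N)$. The sum minus its compensator has variance $O(N^2)$. By Chebyshev and Borel–Cantelli, it is $o(N^2)$ almost surely.

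**Lemma 1.** For a sequence of coupled pairs, let $m_N^Q$ be the average of $\delta_{\tau_x(\eta^N_t,\zeta^N_t)}$ over $(t,x)\in NQ$, where $\tau_x$ is the shift. Almost surely, all limit points of $m^Q_N$ are stationary and translation invariant.

*Proof.* Translation invariance is clear. For a local function $g$, the sum of $g\circ\tau_x$ over the sites of $NQ$ is $O(N)$. Compensating its jumps gives $m_N^Q(\overline{\mathcal L}g)\to0$, where $\overline{\mathcal L}$ is the coupled generator. The function $\overline{\mathcal L}g$ is continuous, and countably many $g$ span a core. ∎

**Lemma 2 (comparison).** Almost surely, every subsequential limit $H$ of the rescaled height difference of a sequence of coupled pairs satisfies
$$H(t,x)\le\max_{|y-x|\le V(t-s)}H(s,y)\qquad(s<t).$$

*Proof.* Fix rational $s<t$, $x$, $m$ and $\varepsilon>0$. Let $f$ be smooth and nondecreasing, zero on $(-\infty,m]$, positive on $(m,\infty)$, and eventually constant. Let $\theta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\varepsilon]$ and to $0$ on $[2\varepsilon,\infty)$. For $s\le r\le t$, put
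$$\varphi(r,y)=e^{-Vr}\theta\big(|y-x|-V(t-r)\big),\qquad\chi=\varphi+|\partial_y\varphi|.$$
Then $\partial_r\varphi=-V\chi$.

Let $H^N$ be the microscopic height difference, and let $\sigma(y)=H^N(y-1)-H^N(y)$ be the difference of the configurations. At microscopic points, evaluate $\varphi$ and $\chi$ at $(r/N,y/N)$. Define
$$F(y)=Nf(H^N(y)/N),\quad e(y)=|F(y)-F(y-1)|,\quad\Theta=\sum_y\varphi(y)\Big(e(y)+\frac{F(y)}N\Big).$$
Taylor's formula gives
$$e(y)=f'(H^N(y)/N)\,|\sigma(y)|+O(1/N).\tag{7}$$
Between rings,
$$\frac{d\Theta}{dr}\le-\frac VN\sum_y\chi(y)e(y).\tag{8}$$

A ring on $y<y'$ adds the same integer $d$ to $H^N$ at all covered bonds. We have $|d|\le K$, and $|d|\le|\sigma(y)|+|\sigma(y')|$ by (2). We bound the increment $\Delta\Theta$ in two ways.

*Any ring.* Let $\Lambda$ be a bounded interval containing a neighbourhood of the spatial support of $\varphi$. Let $k$ be the number of covered bonds in $N\Lambda$, and put $a=\varphi\, f'(H^N/N)\ge0$. By (7),
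$$\Delta\Theta=a(y)\Delta|\sigma(y)|+a(y')\Delta|\sigma(y')|+O(k/N).$$
Now $\Delta|\sigma(y)|+\Delta|\sigma(y')|\le0$ and $|a(y)-a(y')|\le Ck/N$. Hence
$$\Delta\Theta\le Ck/N.\tag{9}$$

*A ring of length at most $L$ such that $\sigma\ge0$ on $[y,y']$, or $\sigma\le0$ on $[y,y']$.* The sign persists after the ring, so the absolute values in $e$ can be removed. Summation by parts gives
$$\Delta\Theta=\sum_{z=y}^{y'-1}\Big[\pm\big(\varphi(z+1)-\varphi(z)\big)+\frac{\varphi(z)}N\Big]\Delta F(z).$$
By (7) and the bound on $d$, we have $|\Delta F(z)|\le e(y)+e(y')+O_L(1/N)$. Therefore
$$\Delta\Theta\le\frac{y'-y}N\big[\chi(y)e(y)+\chi(y')e(y')\big]+O_L(N^{-2}).\tag{10}$$

Now sum over the time interval $[Ns,Nt]$. The compensator of the main terms in (10) is at most $\frac VN\int\sum_y\chi e\,dr$, which (8) cancels. So these rings and the drift together contribute at most $o(N)$.

The other relevant rings of length at most $L$ see both signs of $\sigma$. By compensation, Lemma 1 and (O), there are $o(N^2)$ of them. By (9) they contribute at most $o(N)$.

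By (6) and (9), the longer rings contribute at most $C\varepsilon_LN+o(N)$. Letting $L\to\infty$ gives
$$\limsup_N\,(\Theta_{Nt}-\Theta_{Ns})/N\le0.$$

Suppose that $H(s,\cdot)<m$ on the support of $\varphi(s,\cdot)$. Then $\Theta_{Ns}=0$ eventually along the subsequence. It follows that $\int\varphi(t,y)f(H(t,y))\,dy=0$, so $H(t,x)\le m$. There are countably many choices of parameters, and continuity finishes the proof. ∎

**Lemma 3 (planes).** For each $\rho\in[0,K]$, there is a random initial configuration whose rescaled height converges almost surely to $tG(\rho)-\rho x$.

*Proof.* Let $a\le\rho\le b$ be the nearest points of $\mathcal R$, and let $\ell$ be an affine function equal to $G$ on $[a,b]$. Take a translation invariant coupling $\xi_0\le\zeta_0$ of $\nu_a$ and $\nu_b$. Choose $\eta_0(x)\in\{\xi_0(x),\zeta_0(x)\}$ by i.i.d. coins, so that $\eta_0$ has density $\rho$. Then $\xi_t\le\eta_t\le\zeta_t$.

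By the ergodic theorem, the empirical measure of $\xi$ over $NQ$ converges to a random measure with mean $\nu_a$. This measure is therefore carried by configurations of density $a$. The same holds for $\zeta$ and $b$.

By Lemma 1, every limit $m$ of the empirical measures of $\eta$ is thus a mixture of $\nu_a$ and $\nu_b$. In particular $m(j)=\ell(m(\eta(0)))$.

Along a subsequence on which the rescaled height also converges, to $h$ say,
$$\iint_Q\partial_th=|Q|\,m(j),\qquad-\iint_Q\partial_xh=|Q|\,m(\eta(0)).$$
For the first identity, compensate the rings of length at most $L$, bound the others by (6), and let $L\to\infty$. Hence $\partial_th=\ell(-\partial_xh)$ almost everywhere. This linear equation, with initial value $-\rho x$, has the unique Lipschitz solution $tG(\rho)-\rho x$. ∎

*Proof of Theorem 2.* Let $h$ be a subsequential limit. Compare it with the planes of rational slope, and use continuity in $\rho$. For all $\rho\in[0,K]$ we get
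$$h(t,x)\le\max_{|y-x|\le V(t-s)}[h(s,y)+\rho(y-x)]+(t-s)G(\rho).$$
The reverse inequality holds with a minimum.

Suppose that $\phi$ is smooth and $h-\phi$ has a local maximum at $(t,x)$, with $t>0$. Take $\rho=-\partial_x\phi(t,x)$, which lies in $[0,K]$, and let $s\uparrow t$. This gives $\partial_t\phi\le G(-\partial_x\phi)$ at $(t,x)$. Local minima are treated symmetrically. So $h$ is the viscosity solution. ∎

## 3. An approximate variational formula

From now on the model is concave. Put $r_0=w_{11}+\sum_m\mu_m$. This is positive, since $w_{11}=0$ and (3) would force $\gamma\equiv0$.

### 3.1 A second construction

A *height function* is a map $h:\mathbb Z\to\mathbb Z$ with $\eta(x)=h(x-1)-h(x)\in[0,K]$. Put the following independent clocks on each bond $x$.

- A *threshold ring* of type $(i,j)$ occurs at rate $w_{ij}$. It raises $h(x)$ by one if $\eta(x)\ge i$ and $K-\eta(x+1)\ge j$.
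- A *batch ring* of size $m$ occurs at rate $\mu_m$. It replaces $h(x)$ by $\min\{h(x)+m,\ h(x-1),\ h(x+1)+K\}$.

This gives the correct law for one process. Each ring commutes with adding constants, preserves the pointwise order of heights, and preserves the order of configurations. In particular, the model is attractive.

We check (O) for the coupling of §1.1. Under a stationary translation invariant law, $\mathbb E|\eta_t(0)-\zeta_t(0)|$ is constant. So almost surely no ring strictly reduces the $\ell^1$ distance.

A ring with $U<r_0$ moves a particle whenever that is possible. Fix an interval. With positive probability, during a unit of time no ring crosses its boundary, and repeated sweeps of such rings pack both configurations against its right end. Packed configurations are ordered on the interval. Had it contained discrepancies of both signs, the distance would have strictly decreased. This proves (O), so Theorem 2 applies.

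In the rest of §3 and in §4, all copies use the second construction.

### 3.2 Tubes and sources

Let $\omega_y(x)=K(y-x)^+$. Every height function satisfies $h\le h(y)+\omega_y$. For a finite interval $I$, the function
$$E_Ih=\min_{y\in I}\,(h(y)+\omega_y)$$
is the largest height function that agrees with $h$ on $I$. The map $E_I$ fills the sites to the left of the bonds of $I$ and empties those to their right. It preserves both orders.

Fix $v\ge0$ and write $[x]_t=\lfloor x+vt\rfloor$. For a compact real interval $T$ of length at least $1$, let $I_t=\{[x]_t:x\in T\}$. The *$T$-evolution* uses only the rings at bonds of $I_t$. It applies $E_{I_t}$ at the start, after each ring, and whenever $I_t$ changes. Since $E_I$ is the maximal extension, shrinking $T$ can only raise the heights. In particular, the $T$-evolution lies above the free evolution.

We write *w.o.p.* for "with probability at least $1-C_pn^{-p}$ for every $p$, uniformly in the parameters".

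Going back in time, the interval of bonds on which a given height depends grows by one at each ring at one of its endpoints. Poisson tails give a constant $C_0$ with the following property.

**(F)** If $t-s\le n$ and $T\supset[x-C_0n,x+C_0n]$, then w.o.p. the free evolution and the $T$-evolution, started at time $s$ from the same height, agree at time $t$ at the bond $[x]_t$.

Fix a starting time $s$. A *source* is a triple $(r,y,m)$ with $m\in\mathbb Z$. It is a bottom source if $r=s$ and $y\in I_s$. It is a left or right source if $r>s$ and $y$ is the corresponding endpoint of $I_r$. Only these three kinds are allowed.

Let $\mathcal A$ be a finite deterministic set of sources at distinct space-time points. The process $h^{\mathcal A}$ equals $+\infty$ until the first source and follows the $T$-evolution. At each source it is replaced by $h^{\mathcal A}\wedge(m+\omega_y)$.

**Lemma 4.** If $|\mathcal A|\le Cn$, then for each fixed $t$, w.o.p.,
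$$h^{\mathcal A}_t\ge\min_{\sigma\in\mathcal A}h^{\{\sigma\}}_t-n^{1/4}\quad\text{at every bond}.$$

The proof compares with a blocking measure. That idea comes from the microscopic concavity of Balázs, Komjáthy and Seppäläinen [BKS], which also suggested (3). Approximate variational formulas for ASEP appear in [ACH].

*Proof.* Order the sources along the boundary: down the left side, along the bottom from left to right, and up the right side. Let $\mathcal A_1$ precede $\mathcal A_2$, and put $f=h^{\mathcal A_1}$, $g=h^{\mathcal A_2}$ and $u=h^{\mathcal A_1\cup\mathcal A_2}$. We show that
$$u_t\ge f_t\wedge g_t-Z,\tag{11}$$
where $Z$ has an exponential tail depending only on $q$.

This suffices. Halving $\mathcal A$ recursively uses (11) fewer than $|\mathcal A|$ times, and the total error is at most $\lceil\log_2|\mathcal A|\rceil$ times the largest $Z$.

Let $t_0$ be the first time at which both $f$ and $g$ are finite. Up to and including $t_0$, we have $u=f\wedge g$.

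*Step 1: the configurations satisfy $\eta^f\le\eta^g$ from time $t_0$ on.* If $\mathcal A_1$ has a right source, then all of $\mathcal A_2$ comes later in time. So that source occurs before $t_0$. Likewise, the left sources of $\mathcal A_2$ occur before $t_0$.

From $t_0$ on, therefore, the side sources of $f$ are left sources, which only remove particles. Those of $g$ are right sources, which only add particles. It remains to check the order at $t_0$.

If $t_0>s$, then either $f$ has just been born empty inside the tube, or $g$ has just been born full. If $t_0=s$, let $y$ be the position of the last bottom source of $\mathcal A_1$. Then $\eta^f=0$ on $(y,\infty)$ and $\eta^g=K$ on $(-\infty,y]$.

In particular, $g-f$ is nonincreasing in space from $t_0$ on.

*Step 2: a randomised minimum.* Consider the maps $\psi:\mathbb Z\to\mathbb Z$ with increments in $\{0,1\}$ and with $\psi(k)=k\wedge0$ for large $|k|$. They encode integer partitions, of size $|\psi|=\sum_k(k\wedge0-\psi(k))$. There are $e^{O(\sqrt m)}$ partitions of $m$. So $\pi(\psi)\propto q^{|\psi|}$ is a probability law under which $|\psi|$ has an exponential tail.

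Put $\Phi_\psi(f,g)=f+\psi(g-f)$. This expression is nondecreasing in both arguments and commutes with adding constants. It is therefore a height function, and
$$f\wedge g-|\psi|\le\Phi_\psi(f,g)\le f\wedge g.$$

Condition on everything about the rings except the types of the threshold rings, which remain i.i.d. The evolution on $[t_0,t]$ is then a finite sequence of operations. We prove the following by induction, on an enlarged probability space:

> After each operation there is a $\psi$ of law $\pi$, independent of $(f,g)$, such that $u\ge\bar u:=\Phi_\psi(f,g)$. Its construction does not use future types.

This gives (11), and it holds at $t_0$.

Batch rings and the maps $E_I$ have the form $Oh(x)=\min_y(h(y)+a(x,y))$. Monotonicity gives $O\Phi_\psi(f,g)\ge\Phi_\psi(Of,Og)$, so we keep $\psi$.

For a source $\sigma=m+\omega_y$ of $f$, we have $\bar u\wedge\sigma\ge\Phi_\psi(f\wedge\sigma,g)$, and similarly for $g$. Again we keep $\psi$.

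*Step 3: a threshold ring at $x$.* By monotonicity, it is enough to update $\bar u$ in place of $u$. Write the values of $g-f$ at $x-1,x,x+1$ as $k+m,\ k,\ k-m'$, with $m,m'\ge0$. Let $r$ be the number of increments of $\psi$ equal to $1$ on $[k,k+m]$. Let $r'$ be the number equal to $0$ on $[k-m',k]$. For some $\alpha,\beta$, the local states are:

| | particles at $x$ | vacancies at $x+1$ |
|---|---|---|
| $f$ | $\alpha$ | $\beta+m'$ |
| $\bar u$ | $\alpha+r$ | $\beta+r'$ |
| $g$ | $\alpha+m$ | $\beta$ |

Condition on $(f,g)$ and on which of $f,g$ jump. The law of $\psi$ is still $\pi$. If both jump, so does $\bar u$. If neither jumps, $\bar u$ does not decrease. In these two cases we keep $\psi$.

Suppose that only $g$ jumps, so that the type satisfies $\alpha<i\le\alpha+m$ and $j\le\beta$. Given $\psi$, the probability that $\bar u$ jumps is
$$\frac{\gamma(\alpha+r,\beta)-\gamma(\alpha,\beta)}{\gamma(\alpha+m,\beta)-\gamma(\alpha,\beta)}\ge\frac{1-q^r}{1-q^m}.$$
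The inequality holds because $q^{-i}[\gamma(i,\beta)-\gamma(i-1,\beta)]$ is nonincreasing in $i$, by (3).

Obtain $\psi'$ by resampling $\psi$ on $(k,k+m)$ from $\pi$, given its other values. A word of $m$ increments containing $r$ ones has weight proportional to $q^{\#\{\text{pairs with }0\text{ before }1\}}$. So its first letter is $1$ with probability
$$\binom{m-1}{r-1}_q\Big/\binom mr_q=\frac{1-q^r}{1-q^m}.$$
Couple the resampling with the type so that $\bar u$ jumps whenever this letter is $1$.

After the ring, $\Phi_{\psi'}(f,g)(x)$ is the old $\bar u(x)$ plus this letter. At every other bond it equals $\bar u$, since there $g-f\notin(k,k+m)$. Thus the inequality persists.

If only $f$ jumps, then $i\le\alpha$ and $\beta<j\le\beta+m'$. By (3), $\bar u$ jumps with probability at least $(1-q^{r'})/(1-q^{m'})$. Resample $\psi$ on $(k-m',k)$. The new value of $\Phi_{\psi'}(f,g)(x)$ is the old $\bar u(x)$, plus one if the last increment is $0$. That event has probability exactly $(1-q^{r'})/(1-q^{m'})$, so we couple as before.

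In all four cases, the new $\psi$ has conditional law $\pi$. It is therefore independent of the new $(f,g)$. ∎

**Corollary.** $G$ is concave, and it is positive on $(0,K)$.

*Proof.* Take $v=0$ and two height functions $h,h'$. Apply (F) and Lemma 4 with bottom sources at the levels $(h\wedge h')(y)$. Each such source lies above $h$ or above $h'$. Hence, w.o.p.,
$$(h\wedge h')_n(0)\ge h_n(0)\wedge h'_n(0)-n^{1/4}.$$
For $\rho=(\rho_1+\rho_2)/2$ and any integer $k$,
$$\lfloor-\rho x\rfloor+1\ge(\lfloor-\rho_1x\rfloor+k)\wedge(\lfloor-\rho_2x\rfloor-k).$$
Take $k=\lfloor n(G(\rho_2)-G(\rho_1))/2\rfloor$. Theorem 2 then gives $2G(\rho)\ge G(\rho_1)+G(\rho_2)$.

Each batch ring and each ring of type $(1,1)$ raises $h(x)$ to at least $\min\{h(x)+1,h(x-1),h(x+1)+1\}$. So the evolution from $\omega_0$ dominates the height of a rate $r_0$ TASEP with step initial data. By [Ro] and (5), $\max G\ge r_0/4$. Since $G(0)=G(K)=0$, concavity gives positivity. ∎

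## 4. The flux has no affine piece

Suppose that $G(\rho)=\lambda+v\rho$ on a maximal interval $[a,b]$, with $a<b$. We derive a contradiction.

Exchanging particles and holes and reflecting space transposes $w$ and reverses the sign of $v$. So we may assume $v\ge0$, and we use this $v$ for the tubes. By maximality, $a,b\in\mathcal R$. By the Corollary, $G(a)>0$ or $G(b)>0$. Put
$$\kappa=(b-a)/2,\qquad\rho_0=(a+b)/2.$$

We shall define a scale $W(n)$ that measures both the excess height and the lateral range needed over time $n$. It grows at most like $n^{3/4}$. The two equilibria $\nu_a$ and $\nu_b$ will force it to grow faster.

### 4.1 Passage values

For $s\le t$ and $x,y\in T$, let $h$ be the $T$-evolution started from $\omega_{[y]_s}$ at time $s$. Define
$$D^T(s,y;t,x)=h_t([x]_t)-\lambda(t-s)+\rho_0(x-y).$$
Write $D$ for the free version. The construction gives the following properties.

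**(P1)** Replacing $(x,y)$ by $(x',y')$ changes $D^T$ by at most $2K(|x-x'|+|y-y'|+1)$.

**(P2)** $D^T(s,y;t,x)\le D^T(s,y;r,z)+D^T(r,z;t,x)$.

**(P3)** $D^T\ge D$, and $D^T$ decreases as $T$ grows. It depends only on the clocks in the tube during $(s,t]$. Intervals $T$ at distance at least $1$ use disjoint clocks. Laws are invariant under time-space shifts $(r,z)$ with $z+vr\in\mathbb Z$.

Condition on the clocks up to time $r$, and apply Lemma 4 with bottom sources. This gives:

**(P4)** If $|T|\le Cn$, then w.o.p., for all $x\in T$,
$$D^T(s,y;t,x)\ge\min_{z\in T}\,[D^T(s,y;r,z)+D^T(r,z;t,x)]-n^{1/4}.$$

For $\rho\in\{a,b\}$, let $h^\rho$ be the height of the process started from $\nu_\rho$. Put
$$B^\rho(t,x)=h^\rho_t([x]_t)-\lambda t+\rho x.$$
Since $\mathbb Eh^\rho_t(k)=tG(\rho)-\rho k$, we have $0\le\mathbb EB^\rho\le K$. The inequality $h\le h(y)+\omega_y$ gives
$$D(s,y;t,x)\ge(\rho_0-\rho)(x-y)+B^\rho(t,x)-B^\rho(s,y).\tag{12}$$
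In particular,
$$\mathbb ED(s,y;t,x)\ge\kappa|x-y|-K.\tag{13}$$

The next lemma uses a doubling argument familiar from first-passage percolation; see [A].

**Lemma 5.** If $t-s\le n$, then w.o.p. $D(s,y;t,y)\le Cn^{2/3}$.

*Proof.* Cut $(s,t]$ into $\lceil n\rceil$ pieces of length at most $1$. Resample the clocks in one piece. At the end of that piece, each height changes by at most $K$ times the number of old and new rings at its bond.

By monotonicity, $D(s,y;t,x)$ changes by at most the maximum of these amounts over its backward dependence interval. That interval is determined by later clocks, and it extends on each side by a Poisson number of bonds of mean $O(n)$. The change therefore has $L^p$ norm at most $C_p\log n$.

Burkholder's inequality now gives $\|D-\mathbb ED\|_p\le C_p\sqrt n\log n$. Hence
$$|D-\mathbb ED|\le n^{2/3}\quad\text{w.o.p.}\tag{14}$$

Let $m(t)=\inf_{s,y,x}\mathbb ED(s,y;s+t,x)$, which is at least $-K$. By concavity, $\max_\rho(G(\rho)-v\rho)=\lambda$. So Theorem 2 and (5) give $\mathbb ED(0,0;t,0)=o(t)$; the Poisson number of rings provides uniform integrability. Thus $m(t)=o(t)$.

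By (13), points that attain $m(t)$ to within $1$ satisfy
$$|x-y|\le(m(t)+K+1)/\kappa.\tag{15}$$
Take such points for $m(2t)$. Apply (F) in a tube of width $O(t)$, then (P4) at the middle time, and then (14) at the $O(t)$ intermediate bonds. For large $t$ this gives
$$m(2t)\ge2m(t)-Ct^{2/3}.$$
Iterating, and using $m(t)=o(t)$, we get $m(t)\le Ct^{2/3}$.

By (15), (P1) and shift invariance, $\mathbb ED(s,y;s+t,y)\le C(1+t)^{2/3}$ for all $s,y,t$. Now apply (14). ∎

### 4.2 The scale

Let $W(n)$ be the least positive integer $W$ such that
$$\mathbb P\big(D^{[y-W,y+W]}(s,y;t,y)\le W\big)\ge\tfrac9{10}\quad\text{for all }y\text{ and all }0\le s\le t\le s+n.\tag{16}$$
From now on $W=W(n)$.

**Lemma 6.** For large $n$, we have $cn^{1/3}\le W\le Cn^{3/4}$. Moreover, for each $\varepsilon>0$ there is $p_\varepsilon>0$ such that, for large $n$, all $t-s\le n$, all $y$ and $\rho\in\{a,b\}$,
$$\mathbb P\big(B^\rho(t,y)-B^\rho(s,y)\ge-\varepsilon W\big)\ge p_\varepsilon.\tag{17}$$

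*Proof. Upper bound.* Cut $[s,t]$ into $\lceil n^{1/4}\rceil$ pieces of length at most $n^{3/4}$, and use a tube of half-width $C_0n^{3/4}$. By (F) and Lemma 5, each piece has passage value at most $Cn^{1/2}$ w.o.p. Then (P2) gives $W\le Cn^{3/4}$.

*Moments.* The $k$ tubes of half-width $W$ centred at $y+3iW$, $0\le i<k$, are independent. By (16), (P1) and (P3),
$$\mathbb P\big(D(s,y;t,y)>15KkW\big)\le10^{-k}.$$
Put $X=B^\rho(t,y)-B^\rho(s,y)$. By (12), $X\le D(s,y;t,y)$. Also $\mathbb EX\ge-K$. Therefore
$$\|X^+\|_2\le CW,\qquad\mathbb E|X|\le CW.\tag{18}$$

*Lower bound.* We use a change of measure, in the spirit of [WA]. Take $s=y=0$ and $t=n$, and choose $\rho\in\{a,b\}$ with $G(\rho)>0$. Multiply all rates by $1+\theta$, where $\theta=c_1(nW)^{-1/2}$.

For the clocks in the tube, the relative entropy of this change is at most $C\theta^2nW$. If $c_1$ is small, Pinsker's inequality shows that the event in (16) still has probability at least $4/5$.

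For the free evolution, multiplying the rates is a time change. Since $h^\rho_0\le\omega_0$, with probability at least $4/5$ we have
$$X+Y\le W,\qquad Y=h^\rho_{(1+\theta)n}([0]_n)-h^\rho_n([0]_n).$$
Here $Y$ is a stationary current over a time $\theta n$, which tends to infinity by the upper bound. By Theorem 2, $Y\ge G(\rho)\theta n/2$ with probability tending to one. By (18), $X\ge-CW$ with probability at least $9/10$. Hence $(n/W)^{1/2}\le CW$, which is the lower bound.

*Proof of (17).* Let $P$ be the probability in (17). By (18) and Cauchy–Schwarz,
$$-K\le\mathbb EX\le CW\sqrt P-\varepsilon W(1-P).$$
Since $W\to\infty$, this bounds $P$ from below. ∎

In particular, the error $n^{1/4}$ in Lemma 4 and (P4) is $o(W)$.

### 4.3 Lateral motion has a linear cost

**Lemma 7.** Fix $A,\varepsilon>0$. Uniformly over $|T|\le AW$ and $t-s\le n$, with probability tending to one,
$$D^T(s,y;t,x)\ge\kappa|x-y|-\varepsilon W\quad\text{for all }x,y\in T.$$

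*Proof.* By (P1) and a grid with a bounded number of points, it is enough to treat one pair $x,y$. Take $\rho=a$ if $x\ge y$, and $\rho=b$ otherwise. Fix $k$ and put $z_i=i\lceil AW+1\rceil$. By (P3), the variables
$$X_i=D^{T+z_i}(s,y+z_i;t,x+z_i)-\kappa|x-y|,\qquad1\le i\le k,$$
are i.i.d. By (12), $X_i\ge B^\rho(t,x+z_i)-B^\rho(s,y+z_i)$.

The law $\nu_\rho$ is stationary and has almost sure density $\rho$. So spatial increments of $B^\rho$ over distances $O(W)$ are $o(W)$ in probability, uniformly in time and position. With probability tending to one, therefore,
$$\min_iX_i\ge B^\rho(t,y)-B^\rho(s,y)-\varepsilon W/2.$$
By (17), $\mathbb P(X_1\ge-\varepsilon W)^k\ge p_{\varepsilon/2}-o(1)$. Since $k$ is arbitrary, the lemma follows. ∎

### 4.4 Staying in place also has a cost

Put $\delta=(\kappa\wedge1)/20$.

**Lemma 8.** Fix $A\ge1$. For all large $n$, there are $y$ and $s\le t\le s+n$ such that
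$$\mathbb P\big(D^{[y-AW,y+AW]}(s,y;t,y)>\delta W\big)\ge\delta.$$

*Proof.* Otherwise, along a sequence of $n$,
$$\mathbb P\big(D^{[y-AW,y+AW]}(s,y;t,y)\le\delta W\big)\ge1-\delta\quad\text{for all }y\text{ and }s\le t\le s+n.\tag{19}$$
We show that $W'=\lfloor W/2\rfloor$ then satisfies (16), contradicting the minimality of $W$.

Fix $y,s,t$; all estimates below are uniform in them. Put
$$T=[y-(A+1)W,\ y+(A+1)W],\qquad T'=[y-W',y+W'],\qquad\ell=\kappa W'-2\delta W.$$
Let $z$ range over $\{y-W',y+W'\}$, and let $r$ range over $(s+\mathbb Z)\cap[s,t]$.

*Step 1.* With probability tending to one,
$$D^T(s,y;r,z)\ge\ell\quad\text{and}\quad D^T(r,z;t,y)\ge\ell\qquad\text{for all }r,z.\tag{20}$$

Fix $z$, and consider the first $r$ at which the first inequality fails. This event depends only on the clocks up to time $r$. By (19), with conditional probability at least $1-\delta$ we also have $D^T(r,z;t,z)\le\delta W$. Then (P2) gives $D^T(s,y;t,z)<\kappa W'-\delta W$, which has probability $o(1)$ by Lemma 7.

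For the second inequality, consider the last $r$ at which it fails. This event depends only on the clocks after $r$. Apply (19) to $D^T(s,z;r,z)$, and Lemma 7 to $D^T(s,z;t,y)$.

*Step 2.* Let $h$ be the $T$-evolution started from $\omega_{[y]_s}$ at time $s$. Let $u$ be the $T'$-evolution with the source $(s,[y]_s,0)$ and the sources $(r,[z]_r,m_{r,z})$, where
$$m_{r,z}=\lfloor\ell-\delta W+\lambda(r-s)-\rho_0(z-y)\rfloor.$$
We claim that, with probability tending to one, $h\ge u$ throughout the narrow tube.

On the event (20), we have $h_r([z]_r)\ge u_r([z]_r)+\delta W$ for all $r,z$. Choose a bond within distance $v+1$ of $[z]_r$ that stays in the narrow tube during $[r,r+1]$. At this bond, $h$ does not decrease, and $u$ increases only at the bond's own rings, by at most $K$ each time.

Both heights are $K$-Lipschitz, and $W\ge cn^{1/3}$. So Poisson tails show that, with probability tending to one, $h\ge u$ at both endpoints of the narrow tube at all times in $[s,t]$.

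Initially $h\ge u$. Rings at interior bonds preserve this inequality, and sources only lower $u$. The maps $E_I$ change nothing inside the narrow tube. This proves the claim.

*Step 3.* Apply Lemma 4 to $u$ at time $t$ and bond $[y]_t$. Using $D^{T'}\ge D^T$ and (20), we obtain, with probability tending to one,
$$D^T(s,y;t,y)\ge\min\{D^{T'}(s,y;t,y),\ 2\ell-\delta W-1\}-n^{1/4}.$$
Here $2\ell-\delta W-1\ge15\delta W-C$. By (19), the left side is at most $\delta W$ with probability at least $19/20$. Hence $D^{T'}(s,y;t,y)\le2\delta W\le W'$ with probability at least $19/20-o(1)$. This is the required contradiction. ∎

### 4.5 The contradiction

Fix a large integer $m$ and put $M=m^{10}$. Since $W(n)/n^{4/5}\to0$, there are arbitrarily large $n$ at which this ratio is at least all its later values. For such $n$,
$$W(Mn)\le m^8W.\tag{21}$$
Let $n\to\infty$ along these values, and put $T=[-MW,MW]$.

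Lemma 8, with $A=2M+1$, gives a duration $\tau=t-s\le n$. Define the independent fields
$$D_i(y,x)=D^T((i-1)\tau,y;i\tau,x),\qquad1\le i\le M.$$
Given $i$ and $z\in T$, shift the tube of Lemma 8 to the $i$-th time interval, with its centre within distance $1$ of $z$. The shifted interval contains $T$. By (P3) and (P1), for large $n$,
$$\mathbb P\big(D_i(z,z)>\delta W/2\big)\ge\delta.\tag{22}$$

With probability at least $9/10-o(1)$, the following three statements hold.

- $D^T(0,0;M\tau,0)\le m^8W$, by (16) and (21).
- There are $x_0,\dots,x_M\in T$ with $\sum_iD_i(x_{i-1},x_i)\le D^T(0,0;M\tau,0)+W$, by $M-1$ applications of (P4).
- For every $i$, the quantity $a_i:=D_i(x_{i-1},x_i)+W/M$ is at least $\kappa|x_i-x_{i-1}|$, by Lemma 7.

On this event $\sum_ia_i\le3m^8W$. Split the indices into $m^9$ consecutive blocks of length $m$. In some block, the nonnegative numbers $a_i$ sum to at most $3W/m$.

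All the points $x_{i-1},x_i$ of that block lie within $(3/\kappa+1)W/m$ of a single point $z\in T\cap(W/m)\mathbb Z$. By (P1), for every $i$ in the block,
$$D_i(z,z)\le CW/m+2K,$$
where $C$ depends only on $K$ and $\kappa$. For large $m$ and $n$, this is at most $\delta W/2$.

By (22) and independence, the probability that such a block and such a point exist is at most
$$m^9(2m^{11}+1)(1-\delta)^m.$$
This is less than $1/2$ for large $m$, a contradiction. So $G$ has no affine piece.

## 5. End of the proof of Theorem 1

The flux is concave and has no affine piece, so it is strictly concave. It is affine on every gap of $\mathcal R$, so $\mathcal R=[0,K]$.

Let $\eta_0$ be translation invariant with almost sure density $\rho$. Theorem 2 and uniform integrability give
$$\frac1t\int_0^t\mathbb Ej(\eta_s)\,ds=\frac{\mathbb Eh_t(0)}t\to G(\rho).$$
Every Cesàro limit of the law of $\eta_t$ is thus a mixture $\int\nu_\sigma\,m(d\sigma)$ with $\int\sigma\,dm=\rho$ and $\int G\,dm=G(\rho)$. Strict concavity forces $m=\delta_\rho$.

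Couple $\eta$, as in §1.1, with a process $\zeta$ started independently from $\nu_\rho$. By (O), every Cesàro limit of the pair is ordered. Both components have almost sure density $\rho$, so by translation invariance they are equal. The quantity $\mathbb E|\eta_t(0)-\zeta_t(0)|$ is nonincreasing, and hence
$$\mathbb E|\eta_t(0)-\zeta_t(0)|\to0.\tag{23}$$
This proves convergence to $\nu_\rho$.

Finally, take $\eta_0$ i.i.d. Then $\eta_t$ is a factor of an i.i.d. field, so it is mixing. For local functions $f$ and $g$, (23) shows that $\mathbb E[f(\eta_t)g(\tau_x\eta_t)]\to\nu_\rho(f\cdot g\circ\tau_x)$ uniformly in $x$. Therefore $\nu_\rho$ is mixing. ∎
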